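\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\title{The failure of the index conjecture for log canonical singularities,
and unbounded complements, in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\P{\mathbf{P}}
\def\F{\mathbf{F}}
\def\A{\mathbf{A}}
\def\tX{\widetilde{X}}
\def\tY{\widetilde{Y}}
\def\tB{\widetilde{B}}
\def\tF{\widetilde{F}}
\def\tx{\widetilde{x}}
\def\oC{\overline{C}}
\def\oT{\overline{T}}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\divi}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\maketitle

The {\it index} of a normal singularity $x\in X$ is the least positive
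integer $m$ such that $mK_X$ is Cartier at $x$. By a theorem of Ishii and
Fujino, a complex log canonical (lc) 3-fold singularity has index at most 66
whenever the point $x$ is an lc center \cite{Ishii, Fujino}. (The hypothesis
means that some divisor lying over $x$ has discrepancy $-1$. It excludes
quotient singularities, whose index is arbitrary.) Shokurov conjectured that
there is such a bound in each dimension. This is the case of minimal log
discrepancy zero in his index conjecture; see \cite{Kawakita}.

The bound is also a special case of Shokurov's conjecture on the boundedness
of complements \cite{Shokurov}. That conjecture asks for a member of $|-NK_X|$
with mild singularities, for an integer $N$ depending only on the dimension.
In characteristic zero, it was proved by Birkar for varieties of Fano type
\cite{Birkar}, and by Filipazzi, Moraga, and Xu for lc 3-folds \cite{FMX}.

One would like to have these bounds in characteristic $p>0$ as well, and there
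has been some evidence for them. For an lc center of dimension zero on a
surface, the classification of lc singularities gives index 1, 2, 3, 4, or 6 in
every characteristic \cite[section 3.3]{Kollarsing}. In any dimension, if $X$
is F-pure and $x$ is an lc center, then the index divides $p-1$, because a
Frobenius splitting defines an lc boundary \cite[Theorem 3.3]{HW}. Jiang has
obtained boundedness results for 3-folds of Fano type in large characteristic
\cite{Jiang}. As far as we know, it has been open whether the Ishii--Fujino
theorem holds in a given characteristic $p$, even with a bound that is allowed
to depend on $p$.

We show that it fails for every $p$. For every power $p^e$, there is an lc
3-fold in characteristic $p$ with a closed point which is an lc center of index
exactly $p^e$. The canonical divisor is Cartier at all other points. There are
examples of index $p^e$ in each higher dimension too (Theorem \ref{main}). So
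the index conjecture for lc centers holds in characteristic $p$ exactly in
dimensions at most 2. It follows that lc 3-folds do not have bounded
complements in any positive characteristic (Corollary \ref{localcomp}).

The Ishii--Fujino theorem also fails in mixed characteristic, for 3-dimensional
schemes over the Witt vectors whose generic fiber is Gorenstein (Theorem
\ref{mixed}). Finally, we give two projective versions of the examples
(Theorem \ref{fano}). Complements are unbounded for lc Fano fibrations over a
curve in each characteristic $p$. And there is an lc Fano 3-fold in
characteristic $p$ with no $N$-complement for $N<p/2$.

Our singularities are quotients of Gorenstein lc singularities by a non-linear
action of $\Z/p^e$. The group acts by translations on an ordinary elliptic
curve, which keeps the quotient lc. It acts with wild ramification on a curve
of singular points, which makes the index large. The same two actions give the
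standard examples of wild fibers of elliptic surfaces, studied by
Bombieri--Mumford and Katsura--Ueno \cite{BM, KU}. Koll\'ar used related
surfaces, and cones over them, to construct other pathologies of lc
singularities \cite{Kollarstable}.

The examples are neither isolated nor klt. They do not decide the index
conjecture for projective Calabi--Yau varieties in a fixed characteristic, or
the analog of Birkar's theorem for varieties of Fano type. We return to these
problems in section \ref{questions}.

\section{Wild quotients and cones over elliptic curves}
\label{prelim}

This section contains two lemmas on quotients by finite groups, followed by
the two group actions from which all the examples are built.

Throughout, $k$ is an algebraically closed field of characteristic $p>0$.
Schemes are integral and quasi-projective over $k$, except in section
\ref{mixedsec}, where they are flat and quasi-projective over the ring of Witt
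vectors $W(k)$. Canonical sheaves are taken relative to $k$ or to $W(k)$. The
two lemmas apply in both settings. We use the definitions of
\cite{Kollarsing}. In particular, a pair is lc if every divisor on every normal
birational model has discrepancy at least $-1$. A finite group acts {\it
freely} if all its inertia groups are trivial; then the quotient map is
\'etale.

In characteristic $p$, the quotient of an lc variety by a group acting freely
in codimension 1 need not be lc. The following criterion avoids that problem.

\begin{lemma}
\label{quotient}
Let a finite group $G$ act on a normal scheme $\tX$, freely outside a closed
subset of codimension at least $2$. Suppose that there is a $G$-equivariant
projective birational morphism $\tY\to\tX$, where $\tY$ is normal and $G$ acts
freely on $\tY$. Let $B$ be an effective $\Q$-divisor on $X=\tX/G$, with
pullback $\tB$ on $\tX$. Then $(X,B)$ is lc if and only if $(\tX,\tB)$ is lc.
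In that case, the image of an lc center of $(\tX,\tB)$ is an lc center of
$(X,B)$.
\end{lemma}

\begin{proof}
The quotient map $f\colon \tX\to X$ is \'etale in codimension 1, and so
$K_{\tX}+\tB=f^*(K_X+B)$. By taking norms of local equations, we see that
$K_X+B$ is $\Q$-Cartier if and only if $K_{\tX}+\tB$ is. Assume that these
divisors are $\Q$-Cartier.

Let $Y=\tY/G$. The morphism $\pi\colon Y\to X$ is proper and birational. Write
$K_Y+\Delta=\pi^*(K_X+B)$, and let $\widetilde{\Delta}$ be the pullback of
$\Delta$ to $\tY$. Since $\tY\to Y$ is \'etale, $K_{\tY}+\widetilde{\Delta}$ is
the pullback of $K_{\tX}+\tB$. So we can compute discrepancies using
$(Y,\Delta)$ and $(\tY,\widetilde{\Delta})$. Every divisorial valuation over
$\tY$ restricts to one over $Y$, and every one over $Y$ arises this way. The
two have the same discrepancy, because the finite \'etale cover $\tY\to Y$
remains \'etale after base change to any birational model of $Y$.
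\end{proof}

From now on, $G=\Z/q$, where $q=p^e$ and $e\geq 1$. We will compute indices by
restricting to a $G$-stable curve.

\begin{lemma}
\label{index}
Let $G$ act on a normal scheme $\tX$, freely outside a closed subset of
codimension at least $2$. Let $B$ be a reduced divisor on $X=\tX/G$, possibly
zero, with pullback $\tB$. Let $\Gamma$ be a regular scheme of dimension $1$
with an action of $G$, and let $o\in \Gamma$ be a closed point where
$\Gamma\to\Gamma/G$ has ramification index $q$. Let $i\colon \Gamma\to \tX$ be
a $G$-equivariant morphism, let $\tx=i(o)$, and let $x$ be the image of $\tx$
in $X$.

Suppose that $O(K_{\tX}+\tB)$ is generated near $\tx$ by a rational form
$\Omega$. Suppose also that there is a function $u\in O_{\tX,\tx}$ such that
$u\Omega$ is $G$-invariant and $i^*u$ has finite order $\delta$ at $o$, with
$\delta$ prime to $p$. Then $m(K_X+B)$ is Cartier at $x$ if and only if $q$
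divides $m$.
\end{lemma}

\begin{proof}
The extension of function fields is Galois. So the rational pluricanonical
forms on $X$ are the $G$-invariant ones on $\tX$. Taking the divisor of such a
form commutes with pullback, since $\tX\to X$ is \'etale in codimension 1.

The point $\tx$ is fixed by $G$. Hence $\prod_{\gamma\in G}\gamma(\Omega)$ is
an invariant $q$-canonical form whose divisor is $-q\tB$ near $\tx$. Its
divisor on $X$ is $-qB$ near $x$, and so $q(K_X+B)$ is Cartier at $x$.

Conversely, suppose that $m(K_X+B)$ is Cartier at $x$, with $m>0$. Write a
local generator as $(u\Omega)^m/\varphi$, where $\varphi$ is a rational
function on $X$. On $\tX$, this form has the same divisor as $\Omega^m$ near
$\tx$. Since $\tX$ is normal, $\varphi$ is $u^m$ times a unit of
$O_{\tX,\tx}$. Therefore $i^*\varphi$ is a $G$-invariant element of
$O_{\Gamma,o}$ of order $m\delta$. The order at $o$ of an invariant function is
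a multiple of the ramification index $q$. Since $\delta$ is prime to $p$, it
follows that $q$ divides $m$.
\end{proof}

The first action is on a cone. Let $E$ be an ordinary elliptic curve over $k$.
Identify $G$ with the subgroup of order $q$ in $E(k)$, acting on $E$ by
translations. Let $D$ be the sum of the $q$ points of this subgroup. Since $D$
is $G$-invariant, $G$ acts on the ample line bundle $L=O_E(D)$. Define
$$R=\bigoplus_{m\geq 0}H^0(E,L^m),\qquad C=\Spec R,\qquad
T=\Spec_E\bigoplus_{m\geq 0}L^m.$$
Then $C$ is a normal surface, with a vertex $v$ fixed by $G$. The projective
morphism $T\to C$ contracts the zero section $Z\cong E$ to $v$ and is an
isomorphism elsewhere. The group $G$ acts freely on $T$, because it acts freely
on $E$.

Let $g\in H^0(E,L)$ be the canonical section, with divisor $D$. We view $g$ as
a $G$-invariant function on $C$ and on $T$. If $h$ is an equation for $D$ on an
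open subset of $E$, then over that subset we have
\begin{equation}
\label{local}
g=\tau h,
\end{equation}
where $\tau$ is a linear coordinate on the fibers of $T\to E$. Let $\omega$ be
a nonzero translation-invariant 1-form on $E$, and put
$$\eta=\omega\wedge\frac{dg}{g}=\omega\wedge\frac{d\tau}{\tau}.$$
The first expression shows that $\eta$ is $G$-invariant, and the second shows
that it generates $O(K_T+Z)$. It follows that $\eta$ generates $O(K_C)$. A
normal surface is Cohen--Macaulay, and so $C$ is Gorenstein.

The second action is on a curve. By Witt's theory, the Artin--Schreier
extension $k(z)/k(z^p-z)$ is contained in a cyclic extension of $k(z^p-z)$ of
degree $q$ \cite{Witt}. Identify its Galois group with $G$. An inertia group
over $\infty$ maps onto the quotient $\Z/p$, and hence is all of $G$. Thus $G$
acts faithfully on a smooth curve, with a fixed point $o$. Choose a uniformizer
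$s$ at $o$, and let
$$t=\prod_{\gamma\in G}\gamma(s).$$
Then $t$ is a uniformizer on the quotient curve. The quotient map is separable,
and so $dt\neq 0$. Define a function $u$ by
\begin{equation}
\label{defu}
\frac{dt}{t}=u\,\frac{ds}{s},
\end{equation}
and let $\delta$ be the order of $u$ at $o$.

The essential point is that {\it $\delta$ is positive and prime to $p$}. To see
this, write $t=s^qw$, where $w=\sum_{j\geq 0} w_js^j$ is a unit in $k[[s]]$.
Since $q=0$ in $k$, we have $dt/t=dw/w$, and so
$$u=w^{-1}\sum_{j\geq 0} jw_js^j.$$
Thus $\delta$ is the least $j$ prime to $p$ with $w_j\neq 0$.

Let $\Gamma$ be a $G$-stable affine neighborhood of $o$ in this curve. We take
it small enough that $ds$ generates $O(K_{\Gamma})$, $\divi(s)=o$, and
$\divi(u)=\delta\, o$.

\section{Log canonical singularities of unbounded index}
\label{mainsec}

\begin{theorem}
\label{main}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let
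$n\geq 3$ and $e\geq 1$. Then there are an affine lc variety $X$ of dimension
$n$ over $k$ and a closed point $x\in X$ such that $x$ is an lc center and the
index of $X$ at $x$ is $p^e$.

For $n=3$, the divisor $K_X$ is Cartier outside $x$.
\end{theorem}

The dimension 3 is the smallest possible, by the classification of lc surface
singularities. Explicitly, our 3-fold is the quotient by $\Z/p^e$ of the
hypersurface
$$\{sy=g\}\subset C\times\Gamma\times\A^1_y.$$

To state the corollary, let $X\to U$ be a projective morphism, $b$ a point of
$U$, and $B$ a reduced divisor on $X$, possibly zero. An {\it $N$-complement}
of $(X,B)$ over $b$ is a $\Q$-divisor $B^+\geq B$ such that, over some
neighborhood of $b$, the pair $(X,B^+)$ is lc, $NB^+$ is integral, and
$N(K_X+B^+)\sim 0$. When $U=X$, we speak of an $N$-complement at the point. In
characteristic zero, there is a single integer $N$ that works for every lc
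3-fold pair of this kind which has a complement at all \cite{FMX}.

\begin{corollary}
\label{localcomp}
The variety $X$ of Theorem \ref{main} has an $N$-complement at $x$ if and only
if $p^e$ divides $N$. So boundedness of lc complements fails in every
characteristic $p>0$ and every dimension at least $3$.
\end{corollary}

\begin{proof} (Corollary \ref{localcomp})
If $p^e$ divides $N$, take $B^+=0$. Conversely, let $B^+$ be an $N$-complement.
It is effective and $\Q$-Cartier near $x$. If it passed through $x$, then a
divisor over $x$ with discrepancy $-1$ for $X$ would have discrepancy less than
$-1$ for $(X,B^+)$. So $B^+$ is zero near $x$, and $NK_X$ is Cartier there.
\end{proof}

\begin{proof} (Theorem \ref{main})
We use the cone $C$ and the curve $\Gamma$ from section \ref{prelim}. Let
$r=n-2\geq 1$ and $M=\Gamma\times \A^r$. Write $y_1,\ldots,y_r$ for the
coordinates on $\A^r$, and set $y_0=s$. The map
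$(y_0,\ldots,y_r)\colon M\to\A^{r+1}$ is \'etale. Extend the action of $G$ on
$O(\Gamma)$ to $O(M)$ by
$$\gamma(y_1)=\frac{s}{\gamma(s)}\,y_1,\qquad
\gamma(y_j)=y_j\quad (2\leq j\leq r).$$
This makes sense because $s/\gamma(s)$ is a unit on $\Gamma$. It is a group
action because it is the restriction of the action on the function field
$k(\Gamma)(sy_1,y_2,\ldots,y_r)$ that fixes the $r$ variables shown. In
particular, the function
$$\mu=y_0y_1\cdots y_r$$
is invariant. So $G$ acts diagonally on the two $n$-dimensional hypersurfaces
$$\tX=\{\mu=g\}\subset C\times M,\qquad \tY=\{\mu=g\}\subset T\times M.$$
Let $m_0=(o,0,\ldots,0)\in M$ and $\tx=(v,m_0)\in\tX$. We will show that
$X=\tX/G$ and the image $x$ of $\tx$ have the required properties.

The morphism $\pi\colon\tY\to\tX$ is a base change of $T\to C$. So it is
projective and surjective, and it is an isomorphism outside
$$\Sigma=\{v\}\times\{\mu=0\},$$
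which has dimension $n-2$. The inverse image of $\Sigma$ is the divisor
$S=Z\times\{\mu=0\}$. The group $G$ acts freely on $\tY$, and hence on
$\tX-\Sigma$.

We first describe the pair $(\tY,S)$. Over $E-D$, the function $g$ is a fiber
coordinate on $T$. So the part of $\tY$ over $E-D$ is the smooth variety
$(E-D)\times M$, and there $S$ is the simple normal crossing divisor
$y_0\cdots y_r=0$. Near a point of $D$, choose the equation $h$ in
(\ref{local}) to be an \'etale coordinate on $E$. Over such a neighborhood, the
functions $y_0,\ldots,y_r,\tau,h$ give an \'etale map from $\tY$ to
$$V=\{y_0\cdots y_r=\tau h\}\subset\A^{r+3},$$
and $S$ is the pullback of $\divi(\tau)$.

The hypersurface $V$ is smooth in codimension 1, and so it is a normal
Gorenstein toric variety. The Cartier divisor $\divi(\tau)$ is reduced and
contained in the toric boundary. A toric variety with its full boundary is lc
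in any characteristic, because a toric resolution with its full boundary is
crepant over it. Hence $(V,\divi(\tau))$ is lc. Also, $V$ is smooth where
$\tau\neq 0$, and the locus $h\neq 0$ is dense in $V$. We conclude that $\tY$
is a normal irreducible variety, that $\tY-S$ is smooth, and that $(\tY,S)$ is
lc.

Next, $\tX$ is a hypersurface in the Gorenstein variety $C\times M$, and so it
is Gorenstein. It is irreducible, being the image of $\tY$. It is smooth
outside $\Sigma$, which has codimension 2. By Serre's criterion, $\tX$ is
normal.

The form $\eta\wedge dy_0\wedge\cdots\wedge dy_r$ generates both
$O(K_{C\times M})$ and $O(K_{T\times M}+Z\times M)$. Divide it by $\mu-g$ and
take the residue along $\mu=g$. Up to sign, the result is
$$\Omega=\eta\wedge\frac{ds}{s}\wedge\frac{dy_2}{y_2}\wedge\cdots\wedge
\frac{dy_r}{y_r}.$$
(For $n=3$, this means $\eta\wedge ds/s$.) By adjunction, $\Omega$ generates
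both $O(K_{\tX})$ and $O(K_{\tY}+S)$. Therefore
$$K_{\tY}+S=\pi^*K_{\tX},$$
and $\tX$ is lc.

The curve $Z\times\{m_0\}$ has codimension $r+1$ in $\tY$. At its generic
point, $\tY$ is smooth and the curve is the transverse intersection of the
$r+1$ components of $S$. Blowing it up gives a divisor with discrepancy
$r-(r+1)=-1$. This curve maps to the point $\tx$, and so $\tx$ is an lc center
of $\tX$. By Lemma \ref{quotient}, $X$ is lc and $x$ is an lc center.

We now compute the index. By (\ref{defu}), we have
$$u\Omega=\eta\wedge\frac{dt}{t}\wedge\frac{dy_2}{y_2}\wedge\cdots\wedge
\frac{dy_r}{y_r}.$$
This form is $G$-invariant, since $\eta$, $t$, and $y_2,\ldots,y_r$ are. The
morphism
$$i\colon\Gamma\to\tX,\qquad i(c)=(v,c,0,\ldots,0),$$
is $G$-equivariant and takes $o$ to $\tx$. The function $i^*u$ has order
$\delta$ at $o$, which is prime to $p$. By Lemma \ref{index}, the index of $X$
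at $x$ is $q=p^e$.

Finally, let $n=3$, so that $g=sy_1$ on $\tX$. The open subsets $s\neq 0$ and
$y_1\neq 0$ of $\tX$ are $G$-stable. On the first, $u\Omega$ is an invariant
generator of $O(K_{\tX})$. On the second,
$$\frac{u\Omega}{g^{\delta}}=\frac{u}{s^{\delta}}\,y_1^{-\delta}\,\Omega$$
is an invariant generator. So $K_X$ is Cartier on the images of both subsets.
Any point with $s=y_1=0$ other than $\tx$ lies outside $\Sigma$. There $\tX$ is
smooth and $G$ acts freely, so that $X$ is smooth. Thus $K_X$ is Cartier
outside $x$.
\end{proof}

\begin{remark}
The construction can also be carried out with a cyclic group whose order is
invertible in $k$. In that case the function $u$ in (\ref{defu}) is a unit at
$o$. So $u\Omega$ is an invariant generator of the canonical sheaf, and the
quotient has index 1, however large the group is.
\end{remark}

\section{Unbounded index in mixed characteristic}
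\label{mixedsec}

Replacing the curve $\Gamma$ by the ring of integers in a wildly ramified
extension of $p$-adic fields gives arithmetic examples.

\begin{theorem}
\label{mixed}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let
$e\geq 1$. Then there are an lc scheme $X$ of dimension $3$, flat and of finite
type over $W(k)$, and a point $x$ closed in the special fiber, such that $x$ is
an lc center of index $p^e$. The generic fiber of $X$ is Gorenstein.
\end{theorem}

\begin{proof}
Let $A=W(k)$, with fraction field $K$. We first choose an extension of $K$. Let
$K_1$ be the subfield of $K(\zeta_{p^2})$ of degree $p$ over $K$. The
nontrivial characters of $\Gal(K_1/K)$ have conductor exponent 2
\cite[section IV.4]{SerreLF}. Since $k$ is algebraically closed, $K$ has
cohomological dimension at most 1 \cite[section II.3.3]{SerreGC}. So
$H^1(K,\Z/q)\to H^1(K,\Z/p)$ is surjective, and $K_1$ is contained in a cyclic
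extension $K'/K$ of degree $q=p^e$. This extension is totally ramified.
Identify its Galois group with $G$, let $A'$ be its ring of integers, and let
$s$ be a uniformizer of $A'$.

Write the different of $A'/A$ as $(s^d)$. For $1\leq j\leq e$, there are
$p^j-p^{j-1}$ characters of $G$ of order $p^j$. They have the same conductor
exponent $f_j$, which is an integer, and $f_1=2$. By the
conductor-discriminant formula \cite[section VI.3]{SerreLF},
$$d=\sum_{j=1}^e(p^j-p^{j-1})f_j\equiv -2\pmod{p}.$$
Thus $d+1$ is prime to $p$.

Now let $E$ be the Serre--Tate canonical lift to $A$ of an ordinary elliptic
curve over $k$. Its $p$-divisible group is $\mu_{p^{\infty}}\times\Q_p/\Z_p$
\cite{Katz}. So $E$ has a closed subgroup scheme $D$ isomorphic to the constant
group $G$. Define $L$, $R$, $C$, $T$, $Z$, $g$, and $\eta$ over $A$ by the
formulas of section \ref{prelim}. The ring $R$ is flat over $A$, and its
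formation commutes with base change. So $C$ is flat over $A$ with normal
Gorenstein fibers, and $\eta$ generates its relative canonical sheaf. The
vertex $v$ is now a section of $C\to\Spec A$.

Let $\Gamma=\Spec A'$, with closed point $o$, and let $M=\Spec A'[y]$. Let $G$
act on $M$ by its action on $A'$ together with $\gamma(y)=ys/\gamma(s)$. Define
$$\tX=\{sy=g\}\subset C\times_A M,\qquad \tY=\{sy=g\}\subset T\times_A M,$$
and let $S$ be the restriction of the divisor $Z\times_AM$ to $\tY$. These
schemes have dimension 3. The group $G$ acts freely on $\tY$. The projective
morphism $\pi\colon\tY\to\tX$ is an isomorphism outside the 1-dimensional
subset $\Sigma=v\times_A\{sy=0\}$.

Over $E-D$, the scheme $\tY$ is $(E-D)\times_AM$. It is regular, and $S$ is the
simple normal crossing divisor $sy=0$. Near the fibers over $D$, it is \'etale
over
$$V=\Spec A'[y,\tau,h]/(sy-\tau h),$$
and $S$ is the pullback of $\divi(\tau)$. The hypersurface $V$ is regular
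outside the point $s=y=\tau=h=0$, and hence normal. Its blow-up along the ideal
$(s,\tau)$ is an isomorphism outside that point, and the fiber over that point
is a curve. The two charts of the blow-up are
\begin{align*}
&\Spec A'[a,h], && \tau=sa,\quad y=ah,\\
&\Spec A'[\tau,b,y]/(s-\tau b), && h=by.
\end{align*}
Both are regular, and in both $\divi(\tau)$ is a reduced simple normal crossing
divisor. There is no exceptional divisor, and so $(V,\divi(\tau))$ is lc.
Therefore $\tY$ is normal and $(\tY,S)$ is lc. As in section \ref{mainsec},
$\tX$ is an irreducible Gorenstein scheme which is regular outside $\Sigma$,
and so it is normal.

The residue of $\eta\wedge dy/(sy-g)$ is $\pm\eta/s$. This form generates the
canonical sheaf of $\tX$ relative to $A'$, and also that of $\tY$ twisted by
$S$. The canonical module of $A'$ relative to $A$ is the inverse different
$s^{-d}A'\subset K'$. So, relative to $A$, the form
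$$\Omega=\frac{\eta}{s^{d+1}}$$
generates both $O(K_{\tX})$ and $O(K_{\tY}+S)$. Hence
$K_{\tY}+S=\pi^*K_{\tX}$, and $\tX$ is lc. The two components of $S$ meet along
the special fiber of $Z$, transversally at its generic point. That curve is
therefore an lc center of $(\tY,S)$. Its image is the point $\tx$ of $\Sigma$
where $s=y=0$.

By Lemma \ref{quotient}, $X=\tX/G$ is lc and the image $x$ of $\tx$ is an lc
center. The form $s^{d+1}\Omega=\eta$ is $G$-invariant. Apply Lemma \ref{index}
with $u=s^{d+1}$, and with the map $\Gamma\to\tX$ given by the vertex and
$y=0$. Since $d+1$ is prime to $p$, the index at $x$ is $p^e$. Finally, the
generic fiber of $X$ becomes isomorphic to the cone $C_{K'}$ after extending
scalars to $K'$, and so it is Gorenstein.
\end{proof}

\section{Log canonical Fano varieties without small complements}

Here we replace the affine cone by the projective one. The first part of the
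next theorem gives Fano fibrations with unbounded complements in a fixed
characteristic. The second part shows that lc Fano 3-folds have no bound on
complements that is independent of the characteristic, even after finitely many
primes are excluded.

\begin{theorem}
\label{fano}
Let $k$ be an algebraically closed field of characteristic $p>0$.

(1) For each $e\geq 1$, there are a normal 3-fold $X$ over $k$, a projective
morphism with connected fibers from $X$ onto a smooth curve $U$, and a point
$b\in U$ with the following properties. If $F$ is the reduced fiber over $b$,
then $(X,F)$ is lc and $-(K_X+F)$ is ample over $U$. The pair $(X,F)$ has an
$N$-complement over $b$ if and only if $p^e$ divides $N$.

(2) There is a projective lc 3-fold $X$ over $k$ with $-K_X$ ample which has a
$p$-complement, but has no $N$-complement with $N<p/2$.
\end{theorem}

\begin{proof}
Let $\oC=\Proj R[x_0]$, with $x_0$ of degree 1, be the projective closure of
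the cone $C$ over $k$. Let $H\cong E$ be the divisor at infinity, which is
ample and Cartier. The $\P^1$-bundle $\oT=T\cup H$ over $E$ resolves $\oC$, and
$G$ acts freely on it. The divisor of $\eta$ is $-Z-H$ on $\oT$ and $-H$ on
$\oC$.

For now, let $\Gamma$ be any smooth curve with an action of $G$, and define
$$\tX=\oC\times\Gamma,\qquad \tY=\oT\times\Gamma,\qquad X=\tX/G.$$
Lemma \ref{quotient} applies to $\pi\colon\tY\to\tX$. We have
$K_{\tY}+Z\times\Gamma=\pi^*K_{\tX}$, and so $X$ is lc.

Both parts use the following observation. Let $\Delta$ be an effective
$\Q$-Cartier $\Q$-divisor on $\tX$ such that $(\tX,\Delta)$ is lc. Then {\it
$\Delta$ does not contain the curve $v\times\Gamma$, and its restriction
$\Delta_{\Gamma}$ to that curve has coefficients at most $1$}. Indeed, the pair
$(\tY,Z\times\Gamma+\pi^*\Delta)$ is lc. So $\pi^*\Delta$ does not contain
$Z\times\Gamma$. The restriction of $\pi^*\Delta$ to the smooth surface
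$Z\times\Gamma$ is $Z\times\Delta_{\Gamma}$. Its coefficients are at most 1, by
the easy direction of adjunction \cite[section 4.1]{Kollarsing}.

For (1), take the affine curve $\Gamma$ of section \ref{prelim}. Let
$U=\Gamma/G$, and let $b$ be the image of $o$. The pullback of $F$ is
$\tF=\oC\times o$. The divisor $-(K_{\tX}+\tF)$ is ample over $\Gamma$, and so
$-(K_X+F)$ is ample over $U$. The divisor
$$Z\times\Gamma+H\times\Gamma+\oT\times o$$
on $\tY$ has simple normal crossings. So, if $H_X$ is the image of
$H\times\Gamma$ in $X$, both $(X,F)$ and $(X,F+H_X)$ are lc. The invariant form
$t^{-\delta}(\eta\wedge dt/t)^q$ has divisor $-q(F+H_X)$ on $X$. Thus $F+H_X$
is an $N$-complement whenever $q$ divides $N$.

Conversely, let $B^+$ be an $N$-complement of $(X,F)$ over $b$. After shrinking
$U$, we can apply the observation to its pullback $\tF+\Delta'$, where
$\Delta'$ is effective and $\Q$-Cartier. The restriction of $\tF$ to
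$v\times\Gamma$ already has coefficient 1 at $o$. So $\Delta'$ does not pass
through $(v,o)$, and $N(K_X+F)$ is Cartier at the image of that point. Apply
Lemma \ref{index} with $\Omega=\eta\wedge ds/s$, the function $u$ of
(\ref{defu}), and $i(c)=(v,c)$. It gives that $q$ divides $N$.

For (2), let $e=1$ and $\Gamma=\P^1$, with a generator of $G=\Z/p$ acting by
$z\mapsto z+1$. Then $-K_{\tX}$ is ample, and so $-K_X$ is ample. The invariant
form $(\eta\wedge dz)^p/(z^p-z)$ has divisor $-p\tB$, where
$$\tB=H\times\P^1+\oC\times\infty+\frac{1}{p}\sum_{a\in\F_p}\oC\times a.$$
The pair $(\tX,\tB)$ is lc, as one sees on $\tY$. So $\tB$ is the pullback of a
$p$-complement on $X$.

Now let $\Delta$ be the pullback to $\tX$ of any $N$-complement on $X$. Then
$(\tX,\Delta)$ is lc, and $N\Delta$ is a $G$-invariant Cartier divisor linearly
equivalent to $-NK_{\tX}$. By the observation, $N\Delta_{\Gamma}$ is an
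effective $G$-invariant divisor of degree $2N$ on $\P^1$ whose coefficient at
$\infty$ is at most $N$. So its support contains a point of $\A^1$, and
therefore a whole orbit of $p$ points. It follows that $2N\geq p$.
\end{proof}

\section{Open questions}
\label{questions}

Our computation of the index uses a curve of singular points. Is the index
bounded for {\it isolated} singularities that are lc but not klt, in a given
dimension and characteristic? For arbitrary lc centers, again with the
dimension and characteristic fixed, one can ask whether the part of the index
that is prime to $p$ is bounded.

The wild ramification in Theorem \ref{main} is a local construction, and we do
not know a projective analog with numerically trivial canonical class. Is the
order of $K_X$ bounded for projective lc varieties with $K_X\sim_{\Q}0$, in a
given dimension and characteristic? Similarly, do klt Fano varieties have
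bounded complements in each positive characteristic?

\end{document}
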